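\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\norm}[1]{\Vert#1\Vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title[Invariant subspaces and quasi-analytic growth]{Invariant subspaces,
spectra, and quasi-analytic growth: a converse to Wermer's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A15, 47A10, 47A16, 30D60}
\keywords{Invariant subspaces; growth of powers; Wermer's theorem;
quasi-analytic classes; unimodular eigenvectors; Newton interpolation}

\begin{document}

\begin{abstract}
We prove that Wermer's invariant subspace theorem of 1952 is sharp. For every
regular function $\omega$ with $\sum\omega(n)/n^2=\infty$, and every closed arc
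$K$ of the unit circle, there is an operator $T$ on $\ell^1$ with spectrum $K$
and $\norm{T^n}=O(e^{\omega(|n|)})$, $n\in\Z$, which has no non-trivial closed
invariant subspace. If the spectrum is a point, any rate of growth faster than
polynomial is enough. We also show that every non-empty compact connected subset
of the plane is the spectrum of a Banach space operator without non-trivial
closed invariant subspaces.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the invariant subspaces of a bounded operator $T$ on a
complex Banach space $X$ of dimension greater than $1$. The operator is called
\emph{transitive} if $\{0\}$ and $X$ are its only closed invariant subspaces.
Transitive operators were first constructed by Enflo \cite{En} and Read. Read
obtained examples on $\ell^1$ \cite{R1,R2}, including a quasinilpotent one
\cite{R3}; see \cite{GR} for a unified account. Very recent preprints give
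examples on Hilbert space \cite{H1}, including quasinilpotent ones \cite{H2,H3}.
\par\smallskip
Two classical theorems produce invariant subspaces from the spectrum $\sigma(T)$
and the norms $\norm{T^n}$ alone. By the Riesz decomposition, $T$ is not
transitive if $\sigma(T)$ is disconnected. By Wermer's theorem (\cite{We}, see
also \cite[Ch.~5]{CF}), an invertible operator is not transitive if
\begin{equation}\label{beurling}
\sum_{n\in\Z}\frac{\log^+\norm{T^n}}{1+n^2}<\infty
\end{equation}
and $\sigma(T)$ has more than one point. The last assumption can be omitted when
$\norm{T^n}$ grows at most polynomially in $|n|$. Lyubich and Matsaev \cite{LM}
developed the parallel theory for operators with real spectrum.

Both restrictions in Wermer's theorem have been studied at length. Atzmon
\cite{At1} treated one-point spectra under an asymmetric growth condition, and
Beauzamy \cite{Be} and Atzmon \cite{At2} proved local versions. When
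\eqref{beurling} fails, spectral decompositions may disappear \cite{AS}.
Invariant subspaces have nevertheless been found in this range for large classes
of weighted shifts \cite{Do,EV}. To our knowledge, the following question has
remained open.

\begin{question}\label{q1}
Can condition \eqref{beurling} be weakened in Wermer's theorem? Can the
assumption on the spectrum be removed? More precisely, for which closed subsets
$K$ of the unit circle $\T$ and which functions $\omega$ do the conditions
\begin{equation}\label{class}
\sigma(T)=K,\qquad \norm{T^n}=O(e^{\omega(|n|)})\quad(n\in\Z)
\end{equation}
force $T$ to have a non-trivial closed invariant subspace?
\end{question}

We answer Question \ref{q1} under the usual regularity assumptions of the theory
of quasi-analytic classes. Call $\omega:[0,\infty)\to[0,\infty)$ \emph{regular}
if it is concave, $\omega(0)=0$, $\omega(t)/\log t\to\infty$, and
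$s\mapsto\omega(e^s)$ is convex for large $s$. Such a function is non-decreasing
and subadditive. For large $t$ it can be equal to $(\log t)^2$, $\sqrt t$,
$t/\log t$ or $t/(\log t\,\log\log t)$, for instance.

\begin{theorem}\label{th1}
Let $\omega$ be regular and let $K\subset\T$ be closed and non-empty. The
following assertions are equivalent:
\begin{enumerate}
\item[(i)] no Banach space operator satisfying \eqref{class} is transitive;
\item[(ii)] no operator on $\ell^1$ satisfying \eqref{class} is transitive;
\item[(iii)] either $K$ is disconnected, or $K$ has more than one point and
$\sum_{n\ge1}\omega(n)/n^2<\infty$.
\end{enumerate}
\end{theorem}

So the theorems of Riesz and Wermer already cover all the positive cases. The
main part of Theorem \ref{th1} is the following statement, which also deals with
real spectra.

\begin{theorem}\label{th2}
Let $\omega$ be regular, with $\sum_{n\ge1}\omega(n)/n^2=\infty$.
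\begin{enumerate}
\item[(a)] There is a transitive operator $T$ on $\ell^1$ with $\sigma(T)=\T$ and
$\log\norm{T^n}=o(\omega(|n|))$ as $n\to\pm\infty$.
\item[(b)] There is a transitive operator $A$ on $\ell^1$ with
$\sigma(A)=[-1,1]$ and $\log\norm{e^{itA}}=o(\omega(|t|))$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

The proof starts from an idea which de la Rosa, Frerick, Grivaux and Peris
\cite{DFGP} used to construct chaotic operators. The eigenvectors of a diagonal
operator plus a backward shift are given by the Newton polynomials
$\prod_{p<j}(\lambda-\mu_p)$. They span by triangularity, and they can be
controlled by taking for the $\mu_p$ tightly clustered roots of unity. An
intertwining relation then carries the conclusion to another space. In our
setting the roots of unity are the frequencies of an unknown vector, so we cannot
choose them. But if there are enough of them, some form a tight cluster, and the
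corresponding eigenvectors almost span a weighted $\ell^1$-space. This is where
the divergence of $\sum\omega(n)/n^2$ is used. The order in which we assemble the
resulting finite-dimensional pieces is adapted from Read's working intervals of
decreasing length \cite{R2,GR}.
\par\smallskip
These pieces are constructed in Section 2, and Section 3 contains the proofs of
Theorems \ref{th1} and \ref{th2}. One-point spectra behave differently and are
treated in Section 4. There we construct transitive operators whose powers tend
to zero at any prescribed rate, and transitive operators with any prescribed
connected spectrum.
\par\smallskip
All our examples act on non-reflexive spaces, and nothing from \cite{H1,H2,H3} is
used. We do not know which rates of decay the quasinilpotent constructions of
those preprints allow.

\section{Clusters of unimodular eigenvalues for weighted shifts}

In this section $\omega$ is regular and $\sum\omega(n)/n^2=\infty$. Functions on
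$\Z_N=\Z/N\Z$ are identified with $N$-periodic sequences, and $S$ is the shift
$(Sx)(r)=x(r-1)$. We write $|x|_1=\sum_{r\in\Z_N}|x(r)|$. For a polynomial $p$,
$|p|_1$ is the sum of the moduli of its coefficients. Our aim is the following
finite-dimensional result.

\begin{theorem}\label{th3}
Let $d\ge1$ be an integer, $\eta>0$ and $0<\varepsilon<1$. For every large enough
$N$ there is an even function $a:\Z_N\to[0,\infty)$ with the following
properties.
\begin{enumerate}
\item[(i)] $a(r)=0$ for $N/4\le r\le 3N/4$, and for all $r,j\in\Z$,
\[
|a(r+j)-a(r)|\le(e^{\eta\omega(|j|)}-1)(1+a(r)).
\]
\item[(ii)] Let $x,w:\Z_N\to\C$ satisfy $|x|_1\ge\varepsilon$,
$|ax|_1\le1/\varepsilon$ and $|w|_1\le1/\varepsilon$, with $w$ supported in
$\{0,\dots,d-1\}$. Then there is a polynomial $p$ of degree less than $N$ such
that, with $h=p(S)x$,
\[
|p|_1\le\varepsilon,\qquad |h|_1\le\varepsilon,\qquad |ah-w|_1\le\varepsilon.
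\]
\end{enumerate}
\end{theorem}

Put $\rho(r)=e^{-\eta\omega(|r|)}$, and let $Y$ be the space of sequences $f$ on
$\Z$ with $\norm f_Y=\sum_r\rho(r)|f(r)|<\infty$. For $\lambda\in\T$, the
sequence $E(\lambda)=(\lambda^r)_{r\in\Z}$ is an eigenvector of the backward
shift $B=S^{-1}$ on $Y$.

Given $\mu_0,\dots,\mu_j\in\T$, let $e_j=e_j(\mu_0,\dots,\mu_j)$ be the sequence
whose $r$-th term is the divided difference of $\lambda\mapsto\lambda^r$ at these
nodes. For $r\ge0$ this term is the sum of all monomials of degree $r-j$ in the
$\mu_p$. For $r<0$ it is $(-1)^j(\mu_0\cdots\mu_j)^{-1}$ times the sum of all
monomials of degree $-r-1$ in the $\mu_p^{-1}$. In both cases
$|e_j(r)|\le|\binom rj|$. Since $\rho$ decreases faster than any power of $|r|$,
the map $e_j:\T^{j+1}\to Y$ is continuous.

We have $Be_j=\mu_je_j+e_{j-1}$, with $e_{-1}=0$. Thus $B$ acts on the vectors
$e_j$ as a diagonal operator plus a backward shift, and Newton's formula
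\begin{equation}\label{newton}
E(\lambda)=\sum_{j<q}\Big(\prod_{p<j}(\lambda-\mu_p)\Big)e_j,
\qquad\lambda\in\{\mu_0,\dots,\mu_{q-1}\},
\end{equation}
is the eigenvector formula of \cite{DFGP}. Conversely, for distinct nodes,
\begin{equation}\label{lagrange}
e_j=\sum_{i\le j}\Big(\prod_{p\le j,\ p\ne i}(\mu_i-\mu_p)\Big)^{-1}E(\mu_i).
\end{equation}

We need the Denjoy--Carleman theorem in the following form.

\begin{theorem}[{\cite[Theorem 19.11]{Ru}}]\label{DC}
Let $(\kappa_j)_{j\ge0}$ be a positive log-convex sequence such that
$\int_1^\infty\log(\sup_jt^j/\kappa_j)\,t^{-2}dt=\infty$. Let
$g\in C^\infty(\mathbb R)$ satisfy $\norm{g^{(j)}}_\infty=O(\kappa_j)$. If $g$ and
all its derivatives vanish at some point, then $g=0$.
\end{theorem}

\begin{lemma}\label{cluster}
Let $F\subset Y$ be compact and let $\varepsilon>0$. There is an integer $m\ge2$
with the following property. For every $N$, every set $\Lambda$ of at least $m$
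roots of unity of order dividing $N$, and every $f\in F$, there are scalars
$\beta_\lambda$ such that
\[
\sum_{\lambda\in\Lambda}|\beta_\lambda|\le N^m\quad\text{and}\quad
\Big\Vert f-\sum_{\lambda\in\Lambda}\beta_\lambda E(\lambda)\Big\Vert_Y
<\varepsilon .
\]
\end{lemma}

\begin{proof}
We first show that, for each $\lambda\in\T$, the vectors
$e_j(\lambda,\dots,\lambda)=(\binom rj\lambda^{r-j})_r$, $j\ge0$, span a dense
subspace of $Y$. A functional which annihilates them is a sequence
$\varphi=O(\rho)$ with $\sum_r\varphi(r)r^j\lambda^r=0$ for all $j\ge0$. So
$g(t)=\sum_r\varphi(r)e^{irt}$ vanishes at a point together with all its
derivatives.

The function $\psi(s)=\eta\omega(e^s)/2$ is convex on some half-line
$[s_0,\infty)$ with $s_0\ge0$. The sequence
$\kappa_j=\sup_{s\ge s_0}e^{js-\psi(s)}$ is finite and log-convex, and
$\norm{g^{(j)}}_\infty=O(\kappa_j)$ because $\sum_r\rho(r)^{1/2}<\infty$. Given
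$s>s_0$, let $j$ be the integer part of the right derivative $\psi'(s)$. For
$u\ge s_0$,
\[
ju-\psi(u)\le\psi'(s)u-\psi(u)\le\psi'(s)s-\psi(s)\le(j+1)s-\psi(s).
\]
Hence $\log(\sup_jt^j/\kappa_j)\ge\eta\omega(t)/2-\log t$ for large $t$. Theorem
\ref{DC} gives $g=0$, so $\varphi=0$.
\par\smallskip
Thus for each $(\lambda,f)\in\T\times F$, some finite sum
$\sum\alpha_je_j(\lambda,\dots,\lambda)$ is at distance less than $\varepsilon$
from $f$. By continuity, this persists with the same $\alpha_j$ when $f$ and the
nodes are moved slightly. By compactness of $\T\times F$, there are $q$, $C$ and
$\theta>0$ such that, whenever $f\in F$ and $\mu_0,\dots,\mu_{q-1}$ lie in an arc
of length $\theta$, we can find scalars $\alpha_j$ with
\[
\sum_{j<q}|\alpha_j|\le C\quad\text{and}\quad
\Big\Vert f-\sum_{j<q}\alpha_je_j(\mu_0,\dots,\mu_j)\Big\Vert_Y<\varepsilon .
\]
Take $m\ge2$ with $m\ge q\lceil2\pi/\theta\rceil$ and $2^{m-q}\ge C$. Then
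$\Lambda$ has $q$ distinct points in an arc of length $\theta$. Their mutual
distances are at least $4/N$. So the moduli of the coefficients in
\eqref{lagrange} have sum at most $(j+1)(N/4)^j\le N^q$. As $CN^q\le N^m$, the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $F$ be the set of all sequences $w/\rho$, where $w$ is supported in
$\{0,\dots,d-1\}\subset\Z$ and $\sum|w(r)|\le1/\varepsilon$. Let $m$ be given by
Lemma \ref{cluster} for $F$ and $\varepsilon/2$. Set $H=e^{\eta\omega(N/4)}$,
which grows faster than any power of $N$, and define
\[
a(r)=\max(H\rho(r)-1,0),\qquad -N/2<r\le N/2 .
\]
For every $r\in\Z$ we have
$1+a(r)=\max(He^{-\eta\omega(\operatorname{dist}(r,N\Z))},1)$. So (i) holds
because $\omega$ is non-decreasing and subadditive.
\par\smallskip
Let $x$ and $w$ be as in (ii). Write
$x=\sum_{\lambda^N=1}\hat x(\lambda)E(\lambda)$, and put
\[
\Lambda=\{\lambda\ ;\ \lambda^N=1,\ |\hat x(\lambda)|\ge N^{-m-3}\}.
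\]

$\bullet$ \textbf{Step 1:} $\Lambda$ has at least $m$ elements. This is an
estimate of Tur\'an's type \cite{Tu}. Suppose that
$\Lambda=\{\mu_0,\dots,\mu_{q-1}\}$ with $0\le q<m$, and let
$y=\sum_{\lambda\in\Lambda}\hat x(\lambda)E(\lambda)$. Then $|x-y|\le N^{-m-2}$
everywhere. For $0\le r<m$ and $N$ large we have
$|x(r)|\le1/(\varepsilon a(r))\le N^{-m-2}$, and so $|y(r)|\le2N^{-m-2}$.
Expanding the products, we obtain
\[
\Big|\sum_{\lambda\in\Lambda}\hat x(\lambda)\prod_{p<j}(\lambda-\mu_p)\Big|
\le2^{j+1}N^{-m-2}\qquad(j<q).
\]
By \eqref{newton}, for $0\le r<N$,
\[
|y(r)|\le\sum_{j<q}N^j\,2^{j+1}N^{-m-2}\le2^{m+1}N^{-2}.
\]
Hence $|x|_1\le(2^{m+1}+1)/N$. For large $N$ this contradicts
$|x|_1\ge\varepsilon$.
\par\smallskip
$\bullet$ \textbf{Step 2:} construction of $p$. Apply Lemma \ref{cluster} to
$\Lambda$ and $f=w/\rho$, and set
\[
p(\zeta)=\frac1{HN}\sum_{\lambda\in\Lambda}
\frac{\beta_\lambda}{\hat x(\lambda)}\sum_{j=0}^{N-1}(\lambda\zeta)^j .
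\]
Since $SE(\lambda)=\lambda^{-1}E(\lambda)$, we have
$h=p(S)x=H^{-1}\sum_{\lambda\in\Lambda}\beta_\lambda E(\lambda)$. Therefore
$|p|_1\le N^{2m+3}/H$ and $|h|_1\le N^{m+1}/H$. Finally $|a-H\rho|\le1$ on
$(-N/2,N/2]$, so for $N>2d$,
\[
|ah-w|_1\le\norm{Hh-f}_Y+|h|_1\le\varepsilon/2+N^{m+1}/H .
\]
The three bounds are at most $\varepsilon$ when $N$ is large. None of the
conditions imposed on $N$ depends on $x$ or $w$.
\end{proof}

\section{Proofs of Theorems \ref{th1} and \ref{th2}}

\subsection{A transference principle}\label{scheme}
Put $b_i=i(i-1)/2$ for $i\ge1$. Every $n\ge1$ can be written uniquely as
\[
n=n(i,j)=b_{i+1}-j+1,\qquad1\le j\le i,
\]
and we set $k(n)=b_j$. Thus $k(n)<n$. As $n$ runs from $b_i+1$ to $b_{i+1}$,
$k(n)$ takes the values $b_i,b_{i-1},\dots,b_1$ in this order.

Let $Z_n$, $n\ge0$, be finite-dimensional normed spaces. Let $Z$ be their
$\ell^1$-sum and $Z_{00}$ their algebraic direct sum. The components of $z\in Z$
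are denoted by $z_n$, and $z_{\le n}$, $z_{>n}$, $Z_{<n}$, etc.\ have their
obvious meaning. Suppose that we are given linear maps $S,\pi,M,L$ of $Z_{00}$
into itself, with $\pi=M=0$ on $Z_0$ and
\[
SZ_n\subset Z_n,\qquad\pi Z_n\subset Z_{n-1},\qquad MZ_n\subset Z_{k(n)},\qquad
LZ_n\subset Z_{n+1}.
\]
The map $V=\pi+M$ sends $Z_n$ into $Z_{<n}$. So we can define on $Z_{00}$
\[
\Psi=(I-V)^{-1}=I+V+V^2+\cdots\qquad\text{and}\qquad T=\Psi S(I-V).
\]
For $j\ge0$, and for all $j\in\Z$ if $S$ is invertible,
\begin{equation}\label{powers}
T^j=\Psi S^j(I-V)=S^j+\Psi(VS^j-S^jV).
\end{equation}

Our first two hypotheses are the following.
\begin{enumerate}
\item[(H1)] $\pi L=I$ and $ML=0$. For $z\in Z_n$,
$\norm{Lz}\le2^{-n-1}\norm z$ and $\norm{LVz}\le\norm z$. Each $Z_n$ is the
$\ell^1$-direct sum of $LZ_{n-1}$ and a non-zero subspace $Z_n'$ (with
$Z_0'=Z_0$).
\item[(H2)] $T$ extends to a bounded operator on $Z$.
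\end{enumerate}
Let $c_n$ be the smallest constant $c\ge1$ such that
\begin{equation}\label{cn}
\norm{\Psi z}\le c\norm{Lz}\qquad\text{for all }z\in Z_{<n}.
\end{equation}
The sequence $(c_n)$ is non-decreasing. Note that $c_n$ is known as soon as
$Z_0,\dots,Z_{n-1}$, the maps between them, and the numbers $\norm{Lz}$ for
$z\in Z_{n-1}$ are fixed. The last hypothesis is:
\begin{enumerate}
\item[(H3)] Let $n\ge1$, $z\in Z$ and $w\in Z_{k(n)}$ satisfy $\norm z\le1$,
$\norm{\Psi\pi z_n}\ge2^{-n}/c_n$ and $\norm{Lw}\le1$. Then there is a polynomial
$p$ such that
\[
\norm{p(T)z-\Psi w}\le\norm{Lw}+6\cdot2^{-n}.
\]
\end{enumerate}

By (H1), $L$ and $LV$ extend to $Z$, with norms at most $1/2$ and $1$. Since $L$
is injective on each $Z_n$, the series
\[
(Vz)_n=\pi z_{n+1}+\sum_{k(m)=n}Mz_m
\]
converges for every $z\in Z$ and depends continuously on $z$. We consider the
closed subspace
\[
X=\{x\in Z\ ;\ x_n=(Vx)_n\text{ for all }n\ge0\}=\ker(L-LV).
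\]

\begin{proposition}\label{transfer}
Under {\rm(H1)--(H3)}, the space $X$ is invariant under $T$ and the restriction
$T|_X$ is transitive. Moreover, $X$ is $4$-isomorphic to the $\ell^1$-sum $Z'$ of
the spaces $Z_n'$.
\end{proposition}

\begin{proof}
The intertwining relation $((I-V)Tz)_n=S((I-V)z)_n$ holds on $Z_{00}$, hence on
$Z$ by continuity. So $TX\subset X$.

Let $Z''$ be the closure of $LZ_{00}$. Then $Z=Z'\oplus_1Z''$, and $LV$ is the
identity on $Z''$ because $VL=I$. Hence $z'+z''$ belongs to $X$ if and only if
$(I-L)z''=(L-LV)z'$. Thus $X$ is the graph of the operator
$(I-L)^{-1}(L-LV):Z'\to Z''$, whose norm is at most $3$. This proves the last
assertion.

The equations defining $X$ give, for $x\in X$ and $n\ge0$,
\begin{equation}\label{head}
x_{\le n}=\Psi\big((Vx_{>n})_{\le n}\big).
\end{equation}
Fix $x\in X$ with $\norm x=1$. We show that $x$ is cyclic.
\par\smallskip
$\bullet$ \textbf{Step 1:} for each $j\ge1$, there are infinitely many $n$ with
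$k(n)=b_j$ and $\norm{\Psi\pi x_n}\ge2^{-n}/c_n$.

Write $n_i=n(i,j)$, and suppose that the inequality fails at $n_i$ for all
$i\ge i_0$, where $i_0>j$. Let $i\ge i_0$. An integer $l$ with $b_i<l<n_i$ is not
a value of $k$. For such an $l$, both $x_l$ and the $l$-th component of
$\Psi\pi x_{n_i}$ are therefore equal to $\pi^{n_i-l}x_{n_i}$. It follows that
\begin{equation}\label{small}
\sum_{b_i<l<n_i}\norm{x_l}\le2^{-n_i}/c_{n_i}.
\end{equation}
Write $x_{>b_i}=u+v$, where $u$ collects the components $x_l$ such that
$b_{i'}<l<n_{i'}$ for some $i'\ge i$. The indices $m$ which occur in $v$ satisfy
$m\ge n_i\ge b_i+2$ and $k(m)\le b_j$. So $(Vv)_{\le b_i}$ lies in $Z_{\le b_j}$.
From \eqref{head}, \eqref{cn}, \eqref{small} and $\norm{LV}\le1$ we get
\[
\norm{x_{\le b_i}}\le c_{b_i+1}\norm u+c_{b_j+1}\norm v
\le\sum_{i'\ge i}2^{-n_{i'}}+c_{b_j+1}\norm{x_{>b_i}} .
\]
Letting $i\to\infty$ gives $x=0$, a contradiction.
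\par\smallskip
$\bullet$ \textbf{Step 2:} the closed invariant subspace $X_0$ generated by $x$
is $X$.

By Step 1 and (H3), for every $j\ge1$,
\begin{equation}\label{dist}
\operatorname{dist}(\Psi w,X_0)\le\norm{Lw}\qquad(w\in Z_{b_j}).
\end{equation}
Let $y\in X$ have a finitely supported component in $Z'$. Such vectors are dense
in $X$. For large $m$ we have $y_m\in LZ_{m-1}$, so $My_m=0$. Hence, for large
$n$, $\pi y_{n+1}=y_n$ and \eqref{head} reads $y_{\le n}=\Psi y_n$. Taking
$n=b_j$ and $w=y_n$ in \eqref{dist}, we find
\[
\operatorname{dist}(y,X_0)\le\norm{y_{>b_j}}+\norm{Ly_{b_j}}
\longrightarrow0\qquad(j\to\infty).\qedhere
\]
\end{proof}

We will locate spectra with the following remark. If $z\in Z_n$ and $Vz=0$, then
\begin{equation}\label{lift}
\tilde z=z+Lz+L^2z+\cdots\in X\qquad\text{and}\qquad
\norm{\tilde z-z}\le2^{-n}\norm z .
\end{equation}

\subsection{Proof of Theorem \ref{th2}(a)}\label{circle}
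Let $\gamma_n=2^{-n(n+1)/2}$. We construct integers $d_n$, each dividing the
next, and functions $a_n:\Z_{d_n}\to[0,\infty)$. We start with $d_0=1$ and
$Z_0=\C$. For $n\ge1$, $Z_n$ is the space of functions on $\Z_{d_n}$ with the
norm
\[
\norm z=\gamma_n|z|_1+\gamma_{k(n)+1}|a_nz|_1 .
\]
On $Z_n$, the map $S$ is the shift, and
\[
(\pi z)(s)=\sum_{r\equiv s\ (\mathrm{mod}\ d_{n-1})}z(r),\qquad
Mz=\pi^{n-k(n)}(a_nz).
\]
For $z\in Z_{n-1}$, let $Lz\in Z_n$ agree with the periodic sequence $z$ on a
fixed interval of $d_{n-1}$ consecutive zeros of $a_n$, and vanish elsewhere.
Then $\norm{Lz}=\gamma_n|z|_1$. Hypothesis (H1) follows at once, with $Z'$
isometric to $\ell^1$. Also $\pi$ commutes with $S$.

At step $n$ the constant $c_n$ is already known. Put
\[
\tau_n=\frac{2^{-n}}{1+\omega(d_{n-1})},\qquad
\eta_n=\frac{\tau_n\gamma_n}{2c_n},\qquad
\varepsilon_n=\frac{2^{-n}\gamma_n}{c_n^2}.
\]
Apply Theorem \ref{th3} to $d_{n-1}$, $\eta_n$ and $\varepsilon_n$. We take for
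$N=d_n$ a large enough multiple of $d_{n-1}$, with $d_n\ge20\,n\,d_{n-1}$, and we
let $a_n$ be the resulting function.
\par\smallskip
$\bullet$ \textbf{Growth.} Let $z\in Z_n$ with $n\ge1$, and let $j\in\Z$. Write
$k=k(n)$ and $u=(a_n(\cdot+j)-a_n)z$. Then
\[
\norm{S^jz}\le\norm z+\gamma_{k+1}|u|_1,\qquad
(V S^j-S^jV)z=S^j\pi^{n-k}u .
\]
Since $\gamma_n|(1+a_n)z|_1\le\norm z$, Theorem \ref{th3}(i) gives
$|u|_1\le\gamma_n^{-1}(e^{\eta_n\omega(|j|)}-1)\norm z$. By \eqref{powers},
\eqref{cn} and Bernoulli's inequality,
\begin{equation}\label{growth}
\norm{T^jz}\le\Big(1+\frac{2c_n}{\gamma_n}\big(e^{\eta_n\omega(|j|)}-1\big)\Big)
\norm z\le e^{\tau_n\omega(|j|)}\norm z .
\end{equation}
As $Z$ is an $\ell^1$-sum, $T$ and $T^{-1}$ are bounded. In particular (H2)
holds. The argument which shows that $TX\subset X$ also gives $T^{-1}X\subset X$.

On $Z_{\le n}$ we have $T^{d_n}=I$. Together with \eqref{growth} this shows that
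$\norm{T^j}=O(e^{2^{-n}\omega(|j|)})$ for every $n$, so
$\log\norm{T^j}=o(\omega(|j|))$. Since $\omega(t)=O(t)$, it follows that
$\sigma(T|_X)\subset\T$.
\par\smallskip
$\bullet$ \textbf{Hypothesis (H3).} Let $n$, $z$, $w$ be as in (H3), and let
$k=k(n)$. Then
\[
2^{-n}/c_n\le\norm{\Psi\pi z_n}\le c_n|z_n|_1,
\]
so $|z_n|_1\ge\varepsilon_n$. Both $|a_nz_n|_1$ and $|w|_1$ are at most
$1/\gamma_{k+1}\le1/\varepsilon_n$. Let $w'\in Z_n$ agree with $w$ on
$\{0,\dots,d_k-1\}$ and vanish elsewhere. Apply Theorem \ref{th3}(ii) to $z_n$
and $w'$. The resulting $p$ and $h=p(S)z_n$ satisfy
\[
\norm h\le\norm{Lw}+\varepsilon_n,\qquad
\norm{L(Vh-w)}\le\gamma_n|h|_1+\gamma_{k+1}|a_nh-w'|_1\le\varepsilon_n .
\]
Put $v=z_{<n}-Vz_{\le n}$, so that $v\in Z_{<n}$ and $\norm{Lv}\le2$. By
\eqref{powers} and the identity $\Psi h=h+\Psi Vh$,
\[
p(T)z-\Psi w=h+\Psi(Vh-w)+\Psi p(S)v+p(T)z_{>n}.
\]
The second term has norm at most $c_n\varepsilon_n$. The third has norm at most
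$2c_n\varepsilon_n$, because $\norm{LS^jv}=\norm{Lv}$ and
$|p|_1\le\varepsilon_n$. The last has norm at most $2\varepsilon_n$, because
\eqref{growth} shows that $T^j$ has norm at most $e^{1/2}$ on $Z_m$ when $m>n$
and $0\le j<d_n$. The total is at most
$\norm{Lw}+6c_n\varepsilon_n\le\norm{Lw}+6\cdot2^{-n}$.

By Proposition \ref{transfer}, $X$ is isomorphic to $\ell^1$ and $T|_X$ is
transitive.
\par\smallskip
$\bullet$ \textbf{The spectrum.} Let $\lambda\in\T$. Choose $\lambda_n\to\lambda$
with $\lambda_n^{d_{n-1}}=-1$. Let $z^{(n)}\in Z_n$ be equal to $\lambda_n^{-r}$
at the $2nd_{n-1}$ consecutive integers $r$ starting from $\lceil d_n/4\rceil$,
and to $0$ elsewhere. Then $Vz^{(n)}=VSz^{(n)}=0$. Hence $Tz^{(n)}=Sz^{(n)}$, and
\begin{equation}\label{approx}
\norm{(T-\lambda_n)z^{(n)}}=\norm{z^{(n)}}/n .
\end{equation}
By \eqref{lift}, $\lambda$ is an approximate eigenvalue of $T|_X$. Thus
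$\sigma(T|_X)=\T$.\qed

\subsection{Operators with real spectrum: proof of Theorem \ref{th2}(b)}
We keep the preceding construction. Let $J$ act on each $Z_n$ by
$(Jz)(r)=z(-r)$. Since the functions $a_n$ are even, $J$ is an isometry which
commutes with $V$. Hence $JX=X$ and $JTJ=T^{-1}$. Let $P=(I+J)/2$, and let $A$ be
the restriction of $(T+T^{-1})/2$ to $X_+=PX$.

For $x\in X_+$ and $j\ge0$, the vector $PT^jx=(T^j+T^{-j})x/2$ is the $j$-th
Chebyshev polynomial of $A$ applied to $x$. If $x\ne0$, the vectors $T^jx$ span a
dense subspace of $X$, so $x$ is cyclic for $A$. Thus $A$ is transitive.

As $P$ commutes with $T+T^{-1}$, we have $\sigma(A)\subset[-1,1]$. The vectors
$z^{(n)}$ and $Jz^{(n)}$ have disjoint supports, so
$\norm{Pz^{(n)}}=\norm{z^{(n)}}$. By \eqref{approx} and \eqref{lift}, the vectors
$P\tilde z^{(n)}$ are approximate eigenvectors of $A$ for the value
$\operatorname{Re}\lambda$. Hence $\sigma(A)=[-1,1]$. In particular $X_+$ is
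infinite-dimensional. Every infinite-dimensional complemented subspace of
$\ell^1$ is isomorphic to $\ell^1$ \cite{Pe}, so $X_+$ is isomorphic to $\ell^1$.

Finally, write $e^{it(\zeta+\zeta^{-1})/2}=\sum_{j\in\Z}g_j(t)\zeta^j$. Cauchy's
estimates on the circles of radii $1$ and $e^{\pm1}$ give
$|g_j(t)|\le\min(1,e^{2|t|-|j|})$. Therefore
\[
\norm{e^{itA}}\le(8|t|+1)\max_{|j|\le4|t|}\norm{T^j}
+\sum_{j\in\Z}e^{-|j|/2}\norm{T^j}.
\]
The last series converges. Since $\log t=o(\omega(t))$ and
$\omega(4t)\le4\omega(t)$, we obtain
$\log\norm{e^{itA}}=o(\omega(|t|))$.\qed

\subsection{Proof of Theorem \ref{th1}}
The implication (iii)$\Rightarrow$(i) is given by the theorems of Riesz and
Wermer, and (i)$\Rightarrow$(ii) is trivial. Suppose that (iii) fails. Then $K$
is $\T$, a proper closed arc, or a point. In the first two cases
$\sum\omega(n)/n^2=\infty$. Multiplying operators by unimodular scalars, we may
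rotate $K$ freely.

If $K=\T$, we use Theorem \ref{th2}(a).

If $K=\{e^{is}\ ;\ |s|\le\theta\}$ with $0<\theta<\pi$, let $T=e^{i\theta A}$,
with $A$ as in Theorem \ref{th2}(b). It satisfies \eqref{class}. By Runge's
theorem, $i\theta A=\log T$ is a norm limit of polynomials in $T$. So $T$ is
transitive.

If $K=\{1\}$, put $\alpha_j=\inf_{n\ge1}n^{-j}e^{\omega(n)}>0$. Theorem
\ref{th4}(a) below gives a transitive quasinilpotent operator $Q$ on $\ell^1$
with $\norm{Q^j}\le\alpha_j$ for $j\ge1$. Then $T=e^Q$ is transitive for the same
reason as above, $\sigma(T)=\{1\}$, and
\[
\norm{T^n}\le1+\sum_{j\ge1}\frac{|n|^j\alpha_j}{j!}\le e^{1+\omega(|n|)} .
\]
In all three cases (ii) fails.\qed

\section{Other spectra: points and continua}

For a one-point spectrum, quasi-analyticity plays no role. In this section we
apply Proposition \ref{transfer} to spaces $Z_n$ on which all the eigenvalues of
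$S$ coincide. Part (a) of the next theorem is a quantitative form of Read's
theorem \cite{R3}. Part (b) is a converse to the Riesz decomposition theorem.

\begin{theorem}\label{th4}
\leavevmode
\begin{enumerate}
\item[(a)] For every sequence $(\alpha_j)_{j\ge1}$ of positive numbers, there is
a transitive quasinilpotent operator $Q$ on $\ell^1$ with
$\norm{Q^j}\le\alpha_j$ for all $j\ge1$.
\item[(b)] Every non-empty compact connected set $K\subset\C$ is the spectrum of
a transitive operator on an $\ell^1$-sum of finite-dimensional Hilbert spaces.
\end{enumerate}
\end{theorem}

For (b) we use a standard approximation by nilpotent operators, in the spirit of
Herrero's work \cite{He}.

\begin{lemma}\label{bergman}
Let $K\subset\C$ be compact and connected, with $0\in K$. Let $\theta>0$, and let
$U$ be the open $\theta$-neighbourhood of $K$. There is a cyclic nilpotent
operator $R$ on a finite-dimensional Hilbert space such that:
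\begin{enumerate}
\item[(i)] $\norm{f(R)}\le\sup_U|f|$ for every bounded holomorphic function $f$
on $U$;
\item[(ii)] for every $\lambda\in K$, there is a unit vector $g$ with
$\norm{(R-\lambda)g}\le\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the transpose of multiplication by $\zeta$ on the Bergman space of $U$.
The functionals $f\mapsto f^{(r)}(0)$, $0\le r<N$, span a subspace of the dual
which is invariant under the transpose of every multiplier. The restriction $R$
to this subspace is cyclic and nilpotent, and satisfies (i). Since $U$ is
connected, the union of these subspaces is dense. The evaluations at the points
$\lambda\in K$ form a compact set of non-zero eigenvectors, with eigenvalues
$\lambda$. So (ii) holds for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
We treat both parts together, with $K=\{0\}$ in (a) and $\alpha_j=1$ in (b).
After an affine change of variable we may assume that
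$0\in K\subset\{|1+\zeta|\le1\}$.

We take $Z_n=\C[\zeta]/(\zeta^{d_n})$, identified with the polynomials of degree
less than $d_n$. The map $S$ is multiplication by $\zeta$, the map
$\pi:Z_n\to Z_{n-1}$ is reduction modulo $\zeta^{d_{n-1}}$, and $L$ is the
inclusion. We start with $d_0=1$ and $Z_0=\C$. At step $n\ge1$ we define $d_n$,
the norm of $Z_n$, the map $M$ on $Z_n$, and a finite set $\mathcal P_n$ of
polynomials $p$ such that
\begin{equation}\label{tests}
\zeta^{d_{n-1}}\text{ divides }p,\qquad\sup_K|p|<2^{-n}.
\end{equation}

$\bullet$ \textbf{The space $Z_n$.} Write $d=d_{n-1}$ and $k=k(n)$. Choose
$\theta_n\in(0,2^{-n})$ so small that:
\begin{enumerate}
\item[(1)] $\sum_r\theta_n^{r+1}|f_r|\le2^{-n}\norm f$ for all
$f=\sum f_r\zeta^r\in Z_{n-1}$;
\item[(2)] $8\theta_n\le\alpha_j$ for $1\le j<3d$;
\item[(3)] for $1\le l<n$ and $p\in\mathcal P_l$, we have
$\theta_n|p|_1\le2^{-l}$, and $|p|\le2^{-l}$ on the $\theta_n$-neighbourhood of
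$K$.
\end{enumerate}
Let $R_n$ be given by Lemma \ref{bergman} for $\theta_n$. Let $N$ be the
dimension of its space and $\xi$ a cyclic vector. If $K=\{0\}$ we take $N=0$
instead. Put $d_n=2d+N+d_k$. Each $z\in Z_n$ can be written uniquely as
\[
z=f+\zeta^{2d}g+\zeta^{2d+N}w,\qquad\deg f<2d,\quad\deg g<N,\quad w\in Z_k .
\]
This splits $Z_n$ into three \emph{blocks}. With $s_n,t_n>0$ to be chosen, set
\[
\norm z=\sum_r\theta_n^{r+1}|f_r|+s_n\norm{g(R_n)\xi}+t_n\norm{Lw},
\qquad Mz=t_nw .
\]
Here $\norm{Lw}=\sum_r\theta_{k+1}^{r+1}|w_r|$. Hypothesis (H1) holds, by (1).

Let $S_0$ act on the three blocks separately, multiplying $f$, $g$, $w$ by
$\zeta$ modulo $\zeta^{2d}$, $\zeta^N$, $\zeta^{d_k}$ respectively. Its norm is
at most $\theta_n$ on the first block and at most $\theta_{k+1}$ on the third. On
the second block it is isometrically equivalent to $R_n$.

On the third block, $MS^j=S^jM$ and $S^j=S_0^j$, so $T^j=S_0^j$ by
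\eqref{powers}. For $z$ in one of the first two blocks,
\[
T^jz-S_0^jz=(S^j-S_0^j)z+\Psi MS^jz .
\]
The vector $(S^j-S_0^j)z$ lies in the blocks which follow that of $z$. So the
right-hand side is $O(s_n+t_n/s_n)\norm z$ for $s_n\le1$, and it vanishes for
$j\ge d_n$. We choose $s_n$, and then $t_n$, so small that
\begin{equation}\label{close}
\norm{T^jz-S_0^jz}\le\theta_n\norm z\qquad(z\in Z_n,\ j\ge1).
\end{equation}
As $\norm{R_n}\le3$, this will give (H2). It also shows that $T-S_0$ is compact.
\par\smallskip
$\bullet$ \textbf{The set $\mathcal P_n$.} Let $z\in Z_n$ with $\pi z\ne0$, and
let $w\in Z_k$. The vector $h=t_n^{-1}\zeta^{2d+N}w$ satisfies $Vh=w$, so
\[
\norm{\Psi h-\Psi w}=\norm h=\norm{Lw}.
\]
Since $\zeta^d$ does not divide $z$, we have $h=p_0(S)z$ for some polynomial
$p_0$ divisible by $\zeta^d$. The polynomials
\[
p_0(\zeta)\Big(1-\big(1-(1+\zeta/2)^q\big)^{d_n}\Big),\qquad q\ge1,
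\]
are congruent to $p_0$ modulo $\zeta^{d_n}$. They tend to $0$ uniformly on $K$ as
$q\to\infty$, because $p_0(0)=0$ and $|1+\zeta/2|<1$ on $K\setminus\{0\}$. So
$h=p(S)z$ for some $p$ satisfying \eqref{tests}.

The pairs $(z,w)\in Z_n\times Z_k$ with $\norm z\le1$,
$\norm{\Psi\pi z}\ge2^{-n}/c_n$ and $\norm{Lw}\le1$ form a compact set. Hence
there is a finite set $\mathcal P_n$ of polynomials satisfying \eqref{tests} such
that, for each of these pairs, some $p\in\mathcal P_n$ has
\begin{equation}\label{net}
\norm{\Psi p(S)z-\Psi w}<\norm{Lw}+2^{-n}.
\end{equation}
This completes step $n$.
\par\smallskip
$\bullet$ \textbf{Hypothesis (H3).} Let $p\in\mathcal P_n$. By \eqref{tests},
$p(S)$ vanishes on $Z_{<n}$. So $p(T)z_{\le n}=\Psi p(S)z_n$ for all $z\in Z$.

Now let $m>n$. On the first two blocks of $Z_m$, the norm of $p(T)$ is at most
$2\cdot2^{-n}$, by (3), \eqref{close} and Lemma \ref{bergman}(i). On the third
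block $p(T)=p(S_0)$. This operator is zero if $k(m)<n$, and has norm at most
$\theta_{k(m)+1}|p|_1\le2^{-n}$ if $k(m)\ge n$. Hence
$\norm{p(T)z_{>n}}\le2\cdot2^{-n}\norm z$. With \eqref{net}, this gives (H3).

By Proposition \ref{transfer}, $T|_X$ is transitive and $X$ is $4$-isomorphic to
an $\ell^1$-sum of finite-dimensional Hilbert spaces. This sum is $\ell^1$ when
$K=\{0\}$.
\par\smallskip
$\bullet$ \textbf{The spectrum.} Let $\lambda\notin K$. On every block $S_0$ is
nilpotent, so $S_0-\lambda$ is invertible there. The inverses are uniformly
bounded. For the first blocks this holds because $\theta_n\to0$, and for the
second blocks by Lemma \ref{bergman}(i). The third blocks depend, up to isometry,
only on $k(n)$, and $\theta_{k+1}\to0$ as $k\to\infty$.

Thus $S_0-\lambda$ is invertible on $Z$, and $T-\lambda$ is Fredholm of index
$0$. Its range contains $Z_{00}$, since $T$ is nilpotent on each $Z_{\le n}$. So
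$T-\lambda$ is invertible. If $(T-\lambda)z\in X$, then
$(S-\lambda)((I-V)z)_n=0$ for all $n$, whence $z\in X$. This proves that
$\sigma(T|_X)\subset K$.

Equality follows if $K=\{0\}$. Otherwise, $V$ vanishes on the second blocks.
Lemma \ref{bergman}(ii), \eqref{close} and \eqref{lift} then show that every
point of $K$ is an approximate eigenvalue of $T|_X$. This proves (b).
\par\smallskip
$\bullet$ \textbf{Decay of the powers.} Let $K=\{0\}$, so that
$d_n\le3d_{n-1}$, and let $j\ge1$. On the first block of $Z_n$, $T^j$ has norm at
most $2\theta_n$ and vanishes if $j\ge3d_{n-1}$. On the third block it has norm
at most $\theta_{k(n)+1}$ and vanishes if $j\ge d_{k(n)}$. Also $T=0$ on $Z_0$.
By (2), $\norm{T^j}\le\alpha_j/4$. Transporting $T|_X$ to $\ell^1$ gives (a).
\end{proof}

The $\ell^1$-norm enters our proofs through the boundedness of $LV$: infinitely
many spaces $Z_n$ are mapped by $M$ into the same space $Z_{b_j}$, with norms
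bounded below. This cannot be done in an $\ell^2$-sum, so our method does not
answer the following question.

\begin{question}
Does Theorem \ref{th1} remain true with $\ell^2$ in place of $\ell^1$?
\end{question}

\end{document}
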